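\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\bI}{\bar{I}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fib}{fib}
\newcommand{\pf}{\noindent{\bf Proof}: }

\title{Virasoro Constraints For Projective Orbifolds In All Genera}
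\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The Virasoro conjecture of Eguchi, Hori and Xiong \cite{EHX} and Katz (see
\cite{EJX}) asserts that the generating function of the Gromov--Witten
invariants of a compact K\"ahler manifold satisfies an infinite system of
linear differential equations. Liu and Tian \cite{LT} proved its genus zero
part, by an argument which also applies to symplectic manifolds. Jiang and
Tseng \cite{JT} extended the conjecture to orbifolds. In this paper we prove
the conjecture in every genus for every projective orbifold. We also show that
its symplectic version fails in genus one, even when the usual numerical
consistency condition holds.

Let $V$ be a {\it projective orbifold} of dimension $d$, that is, a connected
smooth proper Deligne--Mumford stack over $\bC$ with projective coarse moduli
space. Let $IV$ be its inertia stack, $H=H^*(IV,\bC)$, and $\eta$ the orbifold
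Poincar\'e pairing. Choose a basis $\{\cO_\alpha\}$ of $H$ with $\cO_1=1$, such
that $\cO_\alpha$ has Hodge type $(p_\alpha,q_\alpha)$ and is supported on one
component of $IV$, of age $\iota_\alpha$. Put
\[ b_\alpha=p_\alpha+\iota_\alpha-\frac{d-1}{2}. \]
The {\it correlators} are integrals over the moduli stacks of twisted stable
maps \cite{AGV}:
\[ \langle\tau_{m_1}(\cO_{\alpha_1})\cdots\tau_{m_n}(\cO_{\alpha_n})\rangle_{g,A}
 =\int_{[\cK_{g,n}(V,A)]^{\rm virt}}\prod_{i=1}^n\psi_i^{m_i}\,\ev_i^*\cO_{\alpha_i}, \]
where $\psi_i$ is the cotangent class of the coarse curve. The {\it free energy
functions} and the {\it partition function} are
\[ F_g=\sum_A q^A\Big\langle\exp\sum_{m,\alpha}t^\alpha_m\tau_m(\cO_\alpha)\Big\rangle_{g,A},
 \qquad Z=\exp\sum_{g\ge0}\lambda^{2g-2}F_g . \]
The Virasoro operators $L_k$, $k\ge-1$, are built from $\eta$, $c_1(V)$ and the
$b_\alpha$. They are recalled in section~\ref{sec:op}.

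\begin{conj}[Eguchi--Hori--Xiong, Katz, Jiang--Tseng]\label{conj}
For every compact K\"ahler orbifold, $L_kZ=0$ for all $k\ge-1$.
\end{conj}

Our main result is the following.

\begin{thm}\label{thm:main}
If $V$ is a projective orbifold, then $L_kZ=0$ for all $k\ge-1$.
\end{thm}

\noindent{\bf Remark}: {\it

(1) The theorem covers all genera, all curve classes and all insertions,
including odd and twisted ones. There is no semisimplicity or positivity
hypothesis, and the generic stabilizer of $V$ may be nontrivial.

(2) The proof uses no known case of the conjecture other than the string
equation. When $V$ is a point, it gives the Witten--Kontsevich theorem
\cite{Ko}.

(3) We do not prove Conjecture~\ref{conj} for non-projective K\"ahler
orbifolds. For that, one would need complex analytic versions of the
foundational results in section~\ref{sec:int}.}

\medskip
For a closed symplectic manifold of real dimension $2d$ without odd cohomology,
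the operators are defined in \cite{LT} by taking $p_\alpha$ to be half the
degree of $\cO_\alpha$. The Virasoro relations are then consistent with Hori's
$L_0$ constraint only if
\begin{equation}\label{eqn:chern}
\frac14\sum_\alpha b_\alpha(1-b_\alpha)
=\frac1{24}\Big(\frac{3-d}{2}\chi(V)-\int_Vc_1(V)c_{d-1}(V)\Big).
\end{equation}
Getzler \cite{Ge} noted that this grading meets an obstruction in genus one. We
show that condition (\ref{eqn:chern}) does not remove it.

\begin{thm}\label{thm:symp}
There is a closed simply connected symplectic $10$-manifold which has no odd
rational cohomology and satisfies (\ref{eqn:chern}), but violates the genus-$1$
$L_1$ constraint.
\end{thm}

Theorem~\ref{thm:main} follows from Propositions~\ref{pro:red} and
\ref{pro:main}. The idea is as follows. The tangent complex of the moduli space
is the cohomology of a complex on the curve. We twist this complex by
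$\cO(y-x)$, where $x$ is a point of the curve and $y$ is infinitely near to
$x$. One can still integrate ``differential forms'' on the twisted complex, at
the price of a determinant line bundle $\delta$. We then write down the
$\delta^{-1}$-valued form
\[ \Phi=\varphi(x)^{k}\Big(\frac{\varphi(y)}{\varphi(x)}\Big)^{\frac{d-3}{2}}
 \exp\Big(\int_x^y\frac{u}{\varphi}\,dz\Big)\,\theta\,\frac{dx\,dy}{(y-x)^{k+2}} . \]
Here $(\varphi,u)$ is a twisted infinitesimal automorphism of the curve and of
the pull-back of $\det T_V$, and $\theta$ is a local generator of
$\delta^{-1}$. The exponent $(d-3)/2$ makes $\Phi$ independent of the
coordinate $z$. The $L_k$ constraint is the residue theorem for $\Phi$. The
zeros of $\varphi$ give the dilaton shift, the marked points give the first
order part of $L_k$, and the nodes give the second order part.

For varieties, the conjecture in all genera was proved in the semisimple case
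by Givental and Teleman \cite{Gi,Te} and for curves by Okounkov and
Pandharipande \cite{OP}. Complete intersections are treated in the preprints
\cite{GZZ} (genus one, ambient insertions) and \cite{OA}. For orbifolds, the
known cases include genus zero \cite{JT}, classifying stacks \cite{JK},
semisimple theories \cite{Te} and effective orbifold curves \cite{HJKLTW}.

The closest earlier work is the recent preprint of Liu and Wang \cite{LW}, which
presents an AI-generated proof for all smooth projective varieties. Our argument
shares its outline. In particular, the cofactor map on the derived moduli space,
the passage to curves with a bundle, and the evaluation of one trace both on the
universal curve and at the nodes all appear there. That proof is directed at
$L_2$. Here the closed formula for $\Phi$ treats all $L_k$ together, and its
behavior at stacky markings and nodes produces the ages. We use no result of
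\cite{LW}. The way Hodge degrees arise at a node is the one familiar from the
holomorphic Lefschetz formula \cite{AB}.

In section~\ref{sec:int} we set up integration on derived moduli spaces. In
section~\ref{sec:op} we reduce the constraints to an identity among three
integrals. The form $\Phi$ is constructed in section~\ref{sec:form}, and its
residues are computed in section~\ref{sec:res}. Section~\ref{sec:symp}, which is
independent of this argument, proves Theorem~\ref{thm:symp}.

\section{Integration on derived moduli spaces}\label{sec:int}

\subsection{Conventions}

All stacks are over $\bC$. Pull-backs, push-forwards, fiber products and
symmetric powers are derived. The cotangent complex is denoted by $\bL$. A
morphism is {\it quasi-smooth} if its cotangent complex is perfect of amplitude
$[-1,0]$. Determinants are graded, and for a perfect complex $Q$ of rank $r$ we
write $\Ber Q=(\det Q)[r]$. Odd classes obey the Koszul sign rule.

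The stack of perfect complexes of amplitude $[-1,0]$ is smooth and classical,
with affine spaces of matrices as charts. The same holds for the stack of exact
triangles of such complexes. An equality of functions on these stacks can be
checked on the charts and then pulled back to any derived base.

\subsection{Traces and fiber integrals}

We use Grothendieck duality in the following form (\cite{GR}; see also
\cite{Ni}). A quasi-smooth morphism $f:W\to W'$ with Deligne--Mumford fibers has
an invertible dualizing complex $\omega_f^\bullet$. If $f$ is proper, there is a
trace $\tr_f:f_*\omega_f^\bullet\to\cO$. Both are compatible with base change
and composition. (One passes from schemes to stacks by \'etale descent for
$\omega_f^\bullet$, and by descent along a finite cover for the trace.)

We also use the deformation to the normal bundle \cite{Kh}. This is a
$\mathbb G_m$-equivariant quasi-smooth morphism
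$\hat f:W\times\mathbb A^1\to D_f$ over $\mathbb A^1$, compatible with base
change. Its fiber over $1$ is $f$. Its fiber over $0$ is the zero section of the
vector bundle stack $N_f$ associated with $\bL_f^\vee[1]$.

\begin{lem}\label{lem:dual}
There are isomorphisms $\omega_f^\bullet\cong\Ber\bL_f$, compatible with base
change and composition, which are the usual ones when $W$ and $W'$ are smooth.
\end{lem}
\pf We use a deformation argument as in \cite{CS}. An equivariant line bundle on
$W\times\mathbb A^1$ is a filtered line bundle with a single jump, so its
restrictions to $0$ and $1$ are canonically isomorphic. Apply this to
$\omega_{\hat f}^\bullet\otimes(\Ber\bL_{\hat f})^{-1}$. Over $0$ it has the
usual trivialization, because the zero section of $N_f$ is pulled back from a
morphism of smooth stacks over the stack of complexes. This defines the
isomorphism, compatibly with base change.

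A composition $f'\circ f$ deforms to
$W\times\mathbb A^1\to D_f\to D_{f'\circ f}$. The failure of compatibility is an
invariant unit on $W\times\mathbb A^1$, so it equals its value over $0$. That
value is $1$, because $W\to N_f\to N_{f'\circ f}$ is pulled back from morphisms
of smooth stacks over the stack of triangles. The same argument with an
invariant unit proves the last assertion. $\Box$

\medskip
Let $Q$ be perfect of amplitude $[-1,0]$ and rank $r$. The Koszul complex of a
local presentation of $Q$ gives an isomorphism
\begin{equation}\label{eqn:gor}
R\mathcal{H}om_{\Sym Q}(\cO,\ \Sym Q\otimes\Ber Q)\cong\cO .
\end{equation}
It is unchanged by a change of bases or by adding an acyclic summand, so it is
defined on the stack of complexes. For an exact triangle $Q\to U\to U'$ we have
$\Sym U'=\Sym U\otimes_{\Sym Q}\cO$. Hence the element $1$ of (\ref{eqn:gor})
induces a {\it fiber integral}
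\[ \beta_Q:\Sym^{p+r}U'\longrightarrow\Sym^pU\otimes\Ber Q . \]
It is $\Sym U$-linear, natural in $U$, and compatible with pull-back. Two cases
will occur often.
\begin{itemize}
\item If $U=0$, we get a map $\beta:\Sym^r(Q[1])\to\Ber Q$, given by maximal
minors. This is the cofactor map of \cite{LW}.
\item If $Q=F[1]$ for a vector bundle $F$, then $\beta_Q$ is multiplication by
the top exterior power of $F$.
\end{itemize}

\begin{lem}\label{lem:trans}
If $U\to U'$, $U'\to U''$ and their composite have fibers $Q$, $Q'$, $Q''$ of
amplitude $[-1,0]$, then $\beta_{Q''}=\beta_Q\circ\beta_{Q'}$.
\end{lem}
\pf By naturality we may take $U=Q''$. Both sides are then sections of
(\ref{eqn:gor}) for $Q''$, hence functions on the stack of triangles. By
scaling the differentials and the extension class to zero, we reduce to a split
triangle of complexes with zero differentials. There the Koszul complex of $Q''$
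is the tensor product of the other two. $\Box$

\subsection{Hodge cohomology and the virtual class}

The Hodge cohomology of a derived stack $W$ is the ring
$\bigoplus_pH^*(W,\Sym^p(\bL_W[1]))$. For a smooth proper Deligne--Mumford stack
it is $H^*(W,\bC)$, with $H^{p,q}$ equal to $H^{q-p}(\Sym^p)$. For proper
quasi-smooth $f:W\to W'$, the triangle $\bL_f\to f^*\bL_{W'}[1]\to\bL_W[1]$
defines a push-forward
\[ f_*=\tr_f\circ\,\beta_{\bL_f}. \]
By the two lemmas, it is functorial and satisfies base change and the projection
formula. For smooth stacks it is the usual Gysin map. By base change, the
derived zero locus of a section of a vector bundle therefore has the Euler class
as its class. When $W'$ is a point we write $\int_W$ and $\tr_W$ for $f_*$ and
$\tr_f$.

\begin{lem}\label{lem:virt}
Let $M$ be a proper quasi-smooth Deligne--Mumford stack whose tangent complex
has a global resolution $[E_0\to E_1]$ on the classical truncation $M^{\rm cl}$.
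Let $\Xi$ be a product of Chern classes and classes pulled back from smooth
proper Deligne--Mumford stacks. Then $\int_M\Xi=\int_{[M]^{\rm virt}}\Xi$.
\end{lem}
\pf Extend the deformation space $D$ of $M\to{\rm pt}$ trivially to
$\mathbb P^1$. The closure of $\mathbb P^1\setminus0$ in $D^{\rm cl}$ has special
fiber the intrinsic normal cone $\mathfrak C\subset[E_1/E_0]$ of \cite{BF}; see
\cite{Kh}. Let $D'$ be a functorial resolution of this closure, with special
fiber $\sum m_j\mathfrak C_j$ and each $\mathfrak C_j$ smooth. The stack
$(M\times\mathbb P^1)\times_DD'$ is proper and quasi-smooth, and its fiber over
$1$ is $M$. Since the fibers over $0$ and $1$ have the same divisor class,
\[ \int_M\Xi=\sum_jm_j\int_{M_j}\Xi,\qquad
 M_j=M^{\rm cl}\times_{[E_1/E_0]}\mathfrak C_j . \]
The stack $\mathfrak C_j\times_{[E_1/E_0]}E_1$ is smooth, and it is projective
over $E_1$. Choose a smooth compactification $W_j$ of it which is projective
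over $\mathbb P(E_1\oplus\cO)$. Then $M_j$ is the derived zero locus in $W_j$ of
the tautological section of the universal quotient bundle $\mathcal E$. Hence
$\int_{M_j}\Xi=\int_{W_j}\Xi\,e(\mathcal E)$. As $\sum m_j[\mathfrak C_j]$ pushes
forward to $[\mathfrak C]$, the class $\sum m_j\,e(\mathcal E)\cap[W_j]$ pushes
forward to $[M]^{\rm virt}$. $\Box$

\subsection{Twisted stable maps}\label{sec:maps}

Let $M$ be the derived enhancement of a union of components of
$\cK_{g,n}(V,A)$ with fixed sectors at the markings. It is an open substack of
the derived mapping stack over the stack of twisted curves \cite{STV,HP,Ol}, and
it is proper and quasi-smooth. Let $N$ be its virtual dimension. Global
resolutions exist by \cite{AGOT,Kr}, so Lemma~\ref{lem:virt} applies.

Write $\pi:C_M\to M$ for the universal curve, $D=\sum D_i$ for the marked gerbes
and $f:C_M\to V$ for the universal map. With $T_\pi=\bL_\pi^\vee$, we have
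\begin{equation}\label{eqn:T}
\bL_M[1]=(\pi_*\bT)^\vee,\qquad \bT:=\fib\big(T_\pi(-D)\to f^*T_V\big).
\end{equation}
The first Chern class of a line bundle is the differential of its classifying
map to $B\mathbb G_m$. We fix the sign in (\ref{eqn:T}) and in its analogues so
that this reads as follows.

\medskip\noindent{\bf Weight rule}: {\it Consider the fiber, at a chosen smooth
point, of a line bundle naturally attached to the curve and the map. Its first
Chern class is the functional which sends a vector field fixing the point to its
weight on that fiber.}

\medskip
We need two facts from \cite{AGV} (see also \cite{Ts}). First, $C_M$ is the
moduli space with one more untwisted marking, with the pulled back virtual
class. Second, let $M^\partial\to M$ parametrize a node together with an
ordering $+,-$ of its branches, and let $\tM$ be the moduli space of the possibly
disconnected maps obtained by cutting this node. Then
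\begin{equation}\label{eqn:glue}
M^\partial=\tM\times_{\bI\times\bI}\bI .
\end{equation}
Here $\bI$ is the rigidified inertia stack, and the band is inverted in one
factor. This also holds for the derived enhancements, since a nodal curve is the
push-out of its partial normalization. We identify $H^*(\bI)$ with $H$. On a
component where the band has order $r$, the map $IV\to\bI$ has degree $1/r$.
Hence the class $\Delta$ of $\bI\to\bI\times\bI$ satisfies
\begin{equation}\label{eqn:diag}
r\Delta=\sum_\alpha\cO^\alpha\otimes\cO_\alpha ,
\end{equation}
where the right hand side is the tensor inverse to $\eta$.

\section{Virasoro operators}\label{sec:op}

Let $\rho$ denote $c_1(V)$, and also multiplication by it on $H$. Identify
$\tau_m(\cO_\alpha)$ with $\psi^m\cO_\alpha\in H[\psi]$. Put
$t=\sum t^\alpha_m\psi^m\cO_\alpha$ and $\tilde t=t-\psi\cO_1$. For $k\ge-1$ and
$m\in\mathbb Z$, define
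\begin{eqnarray*}
\ell_k(\psi^m\cO_\alpha)&=&\psi^{m-1}\prod_{j=0}^k\big((m+b_\alpha+j)\psi+\rho\big)\,\cO_\alpha,\\
B_k&=&\sum_{m\ge0}\sum_\alpha(-1)^{m+1}\psi_+^m\cO^\alpha\otimes
 \big[\ell_k(\psi_-^{-m-1}\cO_\alpha)\big]_+ ,
\end{eqnarray*}
where $[\ \cdot\ ]_+$ discards negative powers. A vector or a $2$-tensor $B$
defines a differential operator $\partial_B$ of first or second order. The
operators of \cite{JT}, which for manifolds are those of \cite{LT,Ge}, are
\[ L_k=\partial_{[\ell_k\tilde t]_+}+\frac{\lambda^2}{2}\partial_{B_k}
 +\frac{1}{2\lambda^2}\eta(\rho^{k+1}t_0,t_0)
 +\frac{\delta_{k,0}}4\sum_\alpha(-1)^{p_\alpha+q_\alpha}b_\alpha(1-b_\alpha). \]
They satisfy $[L_j,L_k]=(j-k)L_{j+k}$, and $L_{-1}Z=0$ is the string equation.

From now on $k\ge1$ and
\[ a:=\frac{d-3}{2}. \]
Let $\Xi=\prod_i\psi_i^{m_i}\ev_i^*\cO_{\alpha_i}$. Write $\rho_i=\ev_i^*\rho$ on
$M$ and $\psi=c_1(\omega_\pi(D))$ on $C_M$. Define polynomials
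\[ R=\prod_{j=0}^k\big(\rho+(j-a)\psi\big),\qquad
 R_i=\frac1{\psi_i}\Big(\prod_{j=0}^k\big(\rho_i+(m_i+b_{\alpha_i}+j)\psi_i\big)-\rho_i^{k+1}\Big). \]

\begin{pro}\label{pro:red}
Suppose that
\begin{equation}\label{eqn:main}
\int_{C_M}\Xi\,R-\sum_{i=1}^n\int_M\Xi\,R_i-\frac12\int_{\tM}\Xi\,B_k=0
\end{equation}
whenever $k\ge1$, $(g,n,A)$ is stable and $\Xi$ has Hodge type $(N-k,N-k)$. Then
$L_kZ=0$ for all $k\ge-1$.
\end{pro}
\pf For other Hodge types each term of (\ref{eqn:main}) vanishes. Take the
coefficient of $\lambda^{2g-2}q^A$ in $L_kZ/Z$, differentiate it in the
directions $\tau_{m_i}(\cO_{\alpha_i})$, and set $t=0$. Since
$\ell_k(\psi\cO_1)=R$, in the stable case we get
\[ \sum_i\big\langle\cdots[\ell_k(\psi^{m_i}\cO_{\alpha_i})]_+\cdots\big\rangle_{g,A}
 -\Big\langle R\prod_i\tau_{m_i}(\cO_{\alpha_i})\Big\rangle_{g,A}+\frac12\int_{\tM}\Xi\,B_k . \]
The class $R$ restricts to $\rho_i^{k+1}$ on $D_i$. By the comparison of
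cotangent classes under forgetting a marking, the middle correlator is
\[ \int_{C_M}\Xi\,R+\sum_{i:\,m_i>0}\big\langle\cdots\tau_{m_i-1}(\rho^{k+1}\cO_{\alpha_i})\cdots\big\rangle_{g,A}. \]
So the whole expression is minus the left hand side of (\ref{eqn:main}).

In the unstable cases $A=0$. For $(g,n)=(0,2)$, the three-point correlator
containing $R$ cancels the term $\eta(\rho^{k+1}t_0,t_0)/2$. For $g=0$ and $n<2$
all terms vanish. For $(g,n)=(1,0)$ the only term is $\langle R\rangle_{1,0}$,
which vanishes because $R$ has degree $k+1>1$. Thus $L_kZ=0$ for $k\ge1$.
Finally $2L_0=[L_1,L_{-1}]$. $\Box$

\section{A universal differential form}\label{sec:form}

This section involves $V$ only through its dimension. Let $\fB$ be the stack of
$n$-pointed twisted prestable curves of genus $g$ with a vector bundle $E$ of
rank $d$. Let $\pi:C\to\fB$ be the universal curve and $P=\det E$. Twisted curves
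\cite{Ol} and bundles on them are unobstructed, so $\fB$ and $C$ are smooth and
classical. The bundle $f^*T_V$ defines a morphism $M\to\fB$.

\subsection{Twisting by two infinitely near points}

We call markings and nodes {\it special points}. We use the following local
coordinates $z$ and generators $v$ of $T^{\log}:=\omega_\pi(D)^{-1}$.
\begin{itemize}
\item At a nonspecial point, $z$ is any fiber coordinate and $v=\partial_z$.
\item At a marking with chart $[\{\xi\}/\mu_r]$, we take $z=\xi^r$ and
$v=z\partial_z$.
\item At a node with chart $[\{\xi\xi'=s\}/\mu_r]$, we take $z=\xi^r$,
$z'=\xi'^r$ and $v=(\xi\partial_\xi-\xi'\partial_{\xi'})/r$. The $+$ branch is
the $\xi$-axis.
\end{itemize}
A local frame $e$ of $P$ is always chosen to be an eigenvector of $\mu_r$.

Let $S$ be the infinitesimal neighborhood of order $k+1$ of the logarithmic
diagonal of $C$ over $\fB$. Locally
$S=C\times{\rm Spec}\,\bC[\epsilon]/(\epsilon^{k+2})$, and its two maps to $C$
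are the projection $x$ and $y=\exp(\epsilon v)x$. We also write $x,y$ for the
values of $z$ at these points, and $x'$ for the value of $z'$ at $x$. Near a
special point,
\[ y=Yx,\qquad Y:=\exp\epsilon . \]
At nonspecial points the dualizing sheaf $\omega_{S/\fB}$ is generated by
$dx\,dy/(y-x)^{k+2}$. The trace of $x:S\to C$ is the residue at $\epsilon=0$.

Let $\cL=\cO(y-x)$ on $C\times_\fB S$, pulled back from the coarse curve. It is
generated by $1$ away from the point $x$, and near $x$ by
\[ h=\frac{z-x}{z-y},\qquad\text{which near a node also equals }\ \frac{z'-x'}{Yz'-x'} . \]
Since $\epsilon$ is nilpotent, $h$ is a unit away from $x$. So this defines a
line bundle even when $x$ is a node. It does not depend on the coordinates,
because the ratio of two choices of $h$ is a unit outside codimension two on a
Cohen--Macaulay stack. The section $1$ generates $\cL|_{D_i}$ over all of $S$,
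because for $x$ near $D_i$ we have
\begin{equation}\label{eqn:one}
1=Yh\quad\text{in }\cL|_{D_i}.
\end{equation}

For a complex $G$ on the curve, let $G_\cL=\pi_*(G\otimes\cL)$ and
$G_\cO=\pi_*G$, regarded as complexes on $S$. The line bundle
\[ \delta=\frac{\det T_\pi(-D)_\cL}{\det T_\pi(-D)_\cO}\otimes\frac{\det E_\cO}{\det E_\cL} \]
pulls back to $\det\bT_\cL/\det\bT_\cO$ over $M$. When $x$ is nonspecial, the
inclusions of $\cO(-x)$ in $\cO$ and in $\cL$ give
\begin{equation}\label{eqn:hecke}
\delta^{-1}\cong(\omega_\pi\otimes P)_y\otimes(\omega_\pi\otimes P)_x^{-1}\otimes\cL_y^{d-1}.
\end{equation}
Let $\theta$ be the local generator $(dz\cdot e)_y\,(dz\cdot e)_x^{-1}\,h^{d-1}$
of $\delta^{-1}$. It equals $1$ on the diagonal $\epsilon=0$.

\begin{lem}\label{lem:theta}
The generator $\theta$ extends to a generator across the special points. Along
$x=D_i$, where $\cL$ and hence $\delta$ are trivial, $\theta=Y^{1-\iota}$, where
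$\iota$ is the age of $E$ at $D_i$.
\end{lem}
\pf Near a special point,
\[ \theta=Y\,\Big(\frac{dz}z\cdot e\Big)_y\Big(\frac{dz}z\cdot e\Big)_x^{-1}h^{d-1}. \]
Near a node this formula defines a generator whenever $x$ is not the node. The
nodes have codimension two in $S$, so it extends.

Near $D_i$, push $T_\pi(-D)$ and $E$ forward to the coarse curve. They become
vector bundles with frames $z\partial_z$ and $\xi^{w_j}e_j$, where the $e_j$ are
eigenvectors, $0\le w_j<r$ and $\sum w_j=r\iota$. For these bundles the
construction of (\ref{eqn:hecke}) is also valid at $x=0$. It gives the generator
$Y^{\iota-1}\theta$. At $x=0$ the points $x$ and $y$ coincide on the coarse
curve, so this generator equals $1$. $\Box$

\subsection{Local functionals on vector fields}

Let $\At=\fib(T_\pi(-D)\to\cO[1])$ be the Atiyah complex of $P$. Over $M$, the
morphism $V\to B\mathbb G_m$ given by $\det T_V$ induces a map $\bT\to\At$. There
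is a triangle
\begin{equation}\label{eqn:At}
\At^{\log}\to\At\to\cN[-1],
\end{equation}
where $\At^{\log}$ is a bundle of rank two and $\cN$ is the smoothing line
bundle, supported on the nodes. In the frame $e$, a section of
$\At^{\log}\otimes\cL$ near $x$ has the form
\[ \gamma=h\,(\varphi\,v+u\,\vartheta), \]
where $\vartheta$ is the Euler vector field on the fibers of $P$.

Let $J$ be the bundle on $S$ of logarithmic $(k+1)$-jets at $x$ of such
sections. Its dual has the basis $\varphi_j=(v^j\varphi)(x)$, $u_j=(v^ju)(x)$ for
$0\le j\le k+1$. We set
\[ \cJ=\At_\cL^\vee\times_{(\At^{\log}_\cL)^\vee}J^\vee,\qquad
 \cA=\Sym\cJ=\bigoplus_p\cA_p . \]
Thus $\cJ$ consists of the functionals on vector fields whose restriction to
logarithmic vector fields depends only on the jet at $x$. When $x$ is not a
node, $\At=\At^{\log}$ near $x$. The jet map is then defined on $\At_\cL$ and
gives a splitting $\sigma:J^\vee\to\cJ$.

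\begin{lem}\label{lem:J}
Locally $\cJ\cong J^\vee\oplus\bigoplus_\nu(\cO/s_\nu)\,w_\nu$, where $s_\nu$ runs
over the smoothing parameters of the nodes of the fiber. Near a node with
parameters $(s,w)$, this isomorphism can be chosen so that $\sigma$ fixes every
$u_j$ and every $\varphi_j$ with $j\ge1$, while
\[ \sigma(\varphi_0)=\varphi_0+w\ \text{ where }x\ne0,\qquad
 \sigma(\varphi_0)=\varphi_0\ \text{ where }x'\ne0 . \]
Moreover $\cA$ is a sheaf, and it has no nonzero section supported on the
special points.
\end{lem}
\pf By (\ref{eqn:At}), $\cJ$ is an extension of $J^\vee$ by
$(\cN_\cL[-1])^\vee$, which is locally $\bigoplus\cO/s_\nu$. This proves the
first statement. It also shows that $\cJ$ can be computed from sections over an
affine neighborhood of $x$ and of the nodes.

In a nodal chart,
$T_\pi=[\cO\partial_\xi\oplus\cO\partial_{\xi'}\to\cO\partial_s]$ with
differential $(\xi',\xi)$. As a complex of $\cO_S$-modules, its sections are
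quasi-isomorphic to the direct sum of the sections of $T^{\log}$ and the
subcomplex $[\cO_S\,\xi\partial_\xi\to\cO_S\,\partial_s]$. So we may write
\begin{equation}\label{eqn:gamma}
\gamma=h\Big(\varphi\,v+\frac wr\,\xi\partial_\xi+u\,\vartheta\Big),\qquad sw=0,
\end{equation}
with $w$ constant along the curve. This gives the isomorphism. Where $\xi\neq0$,
the quasi-isomorphism $T_\pi\to T^{\log}$ is the projection to
$\cO\partial_\xi$, which sends $\xi\partial_\xi/r$ to $v$. Where $\xi'\ne0$, it
is the projection to $\cO\partial_{\xi'}$, which sends $\xi\partial_\xi$ to $0$.
This gives the formula for $\sigma$.

The products $s_\nu w_\nu$ form a regular sequence. Hence $\cA$ is a sheaf, and
locally it is a direct sum of quotients of $\cO_S$ by subsets of the $s_\nu$.
These quotients have no sections supported on special points. $\Box$

\medskip
On the diagonal $C\subset S$ we have $\cL=\cO$. Evaluation
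$\gamma\mapsto\gamma(x)\in T_\pi$ defines an injection
$\Omega_\pi\to\cJ|_C$. Let $\cQ$ be its cokernel. Over $M$ the composite
$\Omega_\pi\to\cJ|_C\to\pi^*\bL_M[1]$ is the Kodaira--Spencer map. So the
pull-back of $\cQ$ maps to $\bL_{C_M}[1]$.

\begin{lem}\label{lem:Q}
The local sections $\varphi_1$ and $u_0$ define global sections of $\cQ$. Their
images in $H^0(\bL_{C_M}[1])$ are $-\psi$ and $\rho$.
\end{lem}
\pf Let $\cQ'$ be the cone of $\Omega_\pi\to\At_\cO^\vee$. It is the pull-back of
$\bL[1]$ from the universal curve over the stack of curves with a line bundle.
So $c_1(T^{\log})=-\psi$ and $c_1(P)=\rho$ come from $H^0(\cQ')$. A vector field
fixing a smooth point $x$ has weight $\varphi_1$ on $T_x^{\log}$ and weight $u_0$
on $P_x$. Away from the nodes the lemma is therefore the weight rule.

The fiber of $\cQ\to\cQ'$ is the fiber of $J^\vee\to(\At^{\log}_\cO)^\vee$. It is
perfect of amplitude $[0,1]$, so its local cohomology along the nodes vanishes in
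degrees at most $1$. Hence the two lifts to $\cQ$ extend across the nodes. By
(\ref{eqn:gamma}), near a node $\cQ$ is obtained by imposing
$\xi(\varphi_0+w)=\xi'\varphi_0=0$. So it has no sections supported on the node,
and the extensions are $\varphi_1$ and $u_0$. $\Box$

\subsection{The form and its poles}

Over the nonspecial locus, invert $\sigma(\varphi_0)$ in $\cA$. Let $\cK$ be the
direct image of the result on $S$. By Lemma~\ref{lem:J}, $\cA_k\subset\cK_k$. For
nonspecial $x$ define
\[ \Phi=\varphi(x)^k\Big(\frac{\varphi(y)}{\varphi(x)}\Big)^a
 \exp\Big(\int_x^y\frac u\varphi\,dz\Big)\,\theta\,\frac{dx\,dy}{(y-x)^{k+2}} . \]
We expand this in powers of $y-x$ and apply $\sigma$ to the coefficients.

\begin{lem}\label{lem:inv}
$\Phi$ does not depend on $z$ or $e$. It is therefore a global section of
$\cK_k\otimes\delta^{-1}\otimes\omega_{S/\fB}$.
\end{lem}
\pf Replacing $e$ by $ce$ replaces $u$ by $u-\varphi c'/c$. The exponential is
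multiplied by $c(x)/c(y)$, and $\theta$ by the inverse of this.

Now replace $z$ by $\zeta(z)$, and put $K=(\zeta(y)-\zeta(x))/(y-x)$. Then $h$ is
multiplied by a unit whose values at $x$ and $y$ are $\zeta'(x)/K$ and
$K/\zeta'(y)$. Hence $\varphi(x)$ is multiplied by $K$ and $\varphi(y)$ by
$\zeta'(y)^2/K$, while $u\,dz/\varphi$ is unchanged. In total $\Phi$ is
multiplied by
\[ K^k\cdot\Big(\frac{\zeta'(y)}K\Big)^{2a}\cdot
 \frac{\zeta'(y)}{\zeta'(x)}\Big(\frac K{\zeta'(y)}\Big)^{d-1}\cdot
 \frac{\zeta'(x)\zeta'(y)}{K^{k+2}}
 =\Big(\frac{\zeta'(y)}K\Big)^{2a+3-d}=1.\quad\Box \]

The {\it polar part} of $\Phi$ is its image in
$(\cK_k/\cA_k)\otimes\delta^{-1}\otimes\omega_{S/\fB}$. To describe it, consider
for any local generator $v$ the series
\[ \mathcal F=\varphi_0^k\Big(\frac{\varphi(y)}{\varphi_0}\Big)^a\exp\int_0^\epsilon\frac u\varphi\,d\epsilon . \]
Give $\varphi_i/\varphi_0$ weight $i$ and $u_i/\varphi_0$ weight $i+1$. The
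coefficient of $\epsilon^j$ in $\mathcal F/\varphi_0^k$ is a polynomial of weight
$j$ in these ratios. So a pole at $\varphi_0=0$ occurs only for $j=k+1$, and only
in the monomials in $\varphi_1/\varphi_0$ and $u_0/\varphi_0$. These monomials are
the expansion of $(1+\epsilon\varphi_1/\varphi_0)^{a+u_0/\varphi_1}$. Therefore
\begin{equation}\label{eqn:F}
\mathcal F=G+\frac{\widetilde R\,\epsilon^{k+1}}{(k+1)!\,\varphi_0},\qquad
\widetilde R:=\prod_{j=0}^k\big(u_0+(a-j)\varphi_1\big),
\end{equation}
where $G$ is a polynomial. Setting the higher jets equal to zero gives
\begin{equation}\label{eqn:G}
G\equiv\sum_{l=0}^k\varphi_0^{k-l}\frac{(\epsilon u_0)^l}{l!}
\pmod{\varphi_j,\,u_j\ (j\ge1)} .
\end{equation}
Near special points put
\[ \varpi=\theta\,\frac{Y^a\,dY}{(Y-1)^{k+2}},\qquad
 G'=\frac{G|_{\varphi_0\to\varphi_0+w}-G}{w}, \]
where the division is performed in a polynomial ring.

\begin{pro}\label{pro:poles}
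The polar part of $\Phi$ is a sum $\Pi_C+\sum_i\Pi_i+\Pi_{\rm node}$ of global
sections with the following local descriptions.
\begin{enumerate}
\item $\Pi_C$ is supported on the diagonal and equals
$\displaystyle\frac{\widetilde R}{(k+1)!\,\gamma(x)}\,\frac{d\epsilon}\epsilon$,
where $\gamma(x)=\sigma(\varphi_0)v$.
\item $\Pi_i$ is supported on $x=D_i$ and equals $\sigma(G)\,\varpi\,dx/x$.
\item $\Pi_{\rm node}$ is supported on the nodes. It is represented by
$wG'\varpi\,dx/x$ where $x\ne0$, and by $0$ where $x'\ne0$.
\end{enumerate}
Consequently their coboundaries satisfy
\begin{equation}\label{eqn:res}
\partial\Pi_C+\sum_i\partial\Pi_i+\partial\Pi_{\rm node}=0
\quad\text{in }H^1(S,\cA_k\otimes\delta^{-1}\otimes\omega_{S/\fB}).
\end{equation}
\end{pro}
\pf By Lemma~\ref{lem:Q}, the local sections $\widetilde R$ lift one global
section of $\Sym^{k+1}\cQ$. Two lifts differ by a section of
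$\Omega_\pi\cdot\cA_k|_C$, whose quotient by $\gamma(x)$ is regular. So $\Pi_C$ is
well defined. By (\ref{eqn:F}), it is the entire polar part at nonspecial points.

Near a special point, passing from the generator $\partial_z$ to $z\partial_z$
and substituting $y=Yx$ gives
\[ \Phi=\sigma(\mathcal F)\,\varpi\,\frac{dx}x . \]
This computation is made where $x\neq0$. It holds on the whole nonspecial part of
the chart, because before $\sigma$ is applied both sides are sections of a locally
free sheaf. Since $\epsilon^{k+1}\varpi=d\epsilon/\epsilon$, subtracting $\Pi_C$
leaves $\sigma(G)\,\varpi\,dx/x$. This gives $\Pi_i$. At a node $dx/x$ generates
$\omega_\pi$, so we may also subtract the regular section $G\,\varpi\,dx/x$.
Lemma~\ref{lem:J} then gives $\Pi_{\rm node}$.

Equation (\ref{eqn:res}) holds because the total polar part lifts to the global
section $\Phi$. $\Box$

\section{$L_k$ constraints in all genera}\label{sec:res}

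Let $\Xi$ be as in Proposition~\ref{pro:red}, and put $S_M=S\times_\fB M$. We
first extend $\Xi$ to the twisted complex. Restricting $\bT\otimes\cL$ to $D_i$
and using the generator $1$ of $\cL|_{D_i}$, we get
\begin{equation}\label{eqn:rows}
\bT_\cL\longrightarrow\cO\oplus\ev_i^*T_{\bI}[-1].
\end{equation}
For $\cL=\cO$ the first component is $-\psi_i$, by the weight rule, and the
second is the differential of $\ev_i$. We can therefore use the symmetric powers
of the dual of (\ref{eqn:rows}) to form each factor
$\psi_i^{m_i}\ev_i^*\cO_{\alpha_i}$. The product of these factors is a class
\[ \Xi_\cL\in H^0(S_M,\Sym^{N-k}\bT_\cL^\vee), \]
which restricts to $\Xi$ on the diagonal.

The complex $\bT_\cL^\vee[-1]$ is an infinitesimal deformation of $\bL_M$. So it
has amplitude $[-1,0]$ and rank $N$, and there is a cofactor map
\[ \beta:\Sym^N\bT_\cL^\vee\longrightarrow\delta\otimes\Ber\bL_M . \]
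The map $\bT\to\At$ sends the pull-back of $\cA_k$ to $\Sym^k\bT_\cL^\vee$. We
obtain a linear functional
\[ I:H^1(S,\cA_k\otimes\delta^{-1}\otimes\omega_{S/\fB})\to\bC,\qquad
 I(\kappa)=(k+1)!\,\tr_M\tr_{S_M/M}\beta(\Xi_\cL\,\kappa). \]

We now apply $I$ to the three terms of (\ref{eqn:res}). The conventions for
coboundaries and Kodaira--Spencer maps could change each of the next three
formulas by an overall sign. Such a sign comes from a universal $\cA$-linear map,
so it does not depend on $V$, $g$, $n$, $A$, $k$ or $\Xi$. We fix these signs at
the end of the section.

\begin{lem}\label{lem:IC}
$I(\partial\Pi_C)=\int_{C_M}\Xi\,R$.
\end{lem}
\pf The residue of $d\epsilon/\epsilon$ restricts everything to the diagonal. For
$Q=\Omega_\pi$, the element $1$ of (\ref{eqn:gor}) is the extension of
$\Sym\Omega_\pi$-modules
\[ 0\to\omega_\pi\otimes\Sym\Omega_\pi\to
 \cO\oplus(\omega_\pi\otimes\Sym\Omega_\pi)\to\cO\to0, \]
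whose middle term is a submodule of $\bigoplus_{j\ge0}\omega_\pi^j$. Indeed this
is the Koszul extension away from the nodes, and a function is determined there.

Tensor it with $\cA|_C$ over $\Sym\Omega_\pi$. We get an extension of
$\Sym^{k+1}\cQ$ by $\omega_\pi\otimes\cA_k|_C$, in which the $\widetilde R$ are
local lifts. Away from the nodes its middle term is $\cA_{k+1}|_C$. So division
by $\gamma(x)$ maps the middle term to $\omega_\pi\otimes\cK_k|_C$, and is the
inclusion on $\omega_\pi\otimes\cA_k|_C$. It follows that
$\beta_{\Omega_\pi}(\widetilde R)$ is the coboundary of $\widetilde R/\gamma(x)$.

By Lemma~\ref{lem:Q}, $\widetilde R$ maps to $R$ on $C_M$. By naturality of
$\beta_{\Omega_\pi}$, the trace of this coboundary along $C_M\to M$ is $\pi_*R$.
Hence $I(\partial\Pi_C)=\int_M\Xi\,\pi_*R$. $\Box$

\medskip
For the other two terms we use the formula
\begin{equation}\label{eqn:binom}
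\Res_{Y=1}\frac{\epsilon^l}{l!}\,\frac{Y^c\,dY}{(Y-1)^{k+2}}
=\text{the coefficient of $X^l$ in }\binom{c+X}{k+1}.
\end{equation}
We also note that $v$ vanishes at special points. So when $x$ is special, the jet
map takes values in the constant jets, and we may set $\varphi_j=u_j=0$ for
$j\ge1$.

\begin{lem}\label{lem:Ii}
$I(\partial\Pi_i)=-\int_M\Xi\,R_i$.
\end{lem}
\pf The trace of the coboundary of a simple pole is its residue. So we restrict
to $x=D_i$. There $\cL$ is trivialized by $h=1$, hence $\bT_\cL=\bT_\cO$, and the
weight rule gives $\varphi_0=-\psi_i$ and $u_0=\rho_i$.

By (\ref{eqn:one}), the map (\ref{eqn:rows}) at $D_i$ is $Y^{-1}$ times the
untwisted map. At the other markings it is the untwisted map. Thus
$\Xi_\cL=Y^{-m_i-p_{\alpha_i}}\Xi$. By Lemma~\ref{lem:theta},
$\theta=Y^{1-\iota_{\alpha_i}}$. The total exponent of $Y$ is
\[ a+1-\iota_{\alpha_i}-m_i-p_{\alpha_i}=-(m_i+b_{\alpha_i}). \]
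By (\ref{eqn:G}) and (\ref{eqn:binom}), $I(\partial\Pi_i)$ is the integral of
$\Xi$ times the polynomial part of
\[ (k+1)!\,(-\psi_i)^k\binom{-m_i-b_{\alpha_i}-\rho_i/\psi_i}{k+1}
 =-\frac1{\psi_i}\prod_{j=0}^k\big(\rho_i+(m_i+b_{\alpha_i}+j)\psi_i\big). \]
This polynomial part is $-R_i$. $\Box$

\begin{lem}\label{lem:Inode}
$I(\partial\Pi_{\rm node})=-\frac12\int_{\tM}\Xi\,B_k$.
\end{lem}
\pf Let $\fB^\partial\to\fB$ parametrize a node with ordered branches. Its normal
bundle is $\cN$, and it counts every node twice. We work on a component of
$M^\partial=M\times_\fB\fB^\partial$. Let $r$ be the order of the node, $d'$ the
dimension of its sector and $\iota_\pm$ the ages on the two branches, so that
$\iota_++\iota_-+d'=d$.

{\it Step 1. Two triangles.} Let $\bT^\flat$ and $\At^\flat$ be the fibers of the
maps from $\bT$ and $\At$ to $\cN[-1]$ at the distinguished node. Suppose that $x$
is at this node. The pull-back of $\cL$ to the partial normalization is then
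trivialized by $1$, and $h$ equals $1$ on the $+$ branch and $Y^{-1}$ on the $-$
branch. Trivialize the fiber $\cL_{\rm node}$ by $h$. The definition of
$\bT^\flat$ and the normalization sequence give triangles
\begin{eqnarray}
&&\cN^{-1}[1]\longrightarrow\bT_\cL^\vee\longrightarrow(\bT^\flat_\cL)^\vee,\label{eqn:tri1}\\
&&\Omega_{\bI}[1]\xrightarrow{\ \ev_+^*-Y\ev_-^*\ }\bL_{\tM}[1]\longrightarrow(\bT^\flat_\cL)^\vee .\label{eqn:tri2}
\end{eqnarray}
For $Y=1$ these are the cotangent triangles of $M^\partial\to M$ and
$M^\partial\to\tM$. Taking determinants trivializes $\delta$. It also identifies
the target of the cofactor map $\beta^\flat$ of $(\bT^\flat_\cL)^\vee$ with
$\Ber\bL_{M^\partial}$.

{\it Step 2. The value of $\theta$.} The same two triangles exist when $x$ moves
along the $+$ branch, with $\bL_{\tM}[1]$ replaced by the twisted complex of the
normalized curve and with the first terms tensored by $\cL_{\rm node}^{-1}$. They
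give $\delta=\tilde\delta\otimes\cL_{\rm node}^{d'-1}$, where a tilde refers to
the normalized curve. For $x\ne0$, the isomorphism (\ref{eqn:hecke}) only
involves modifications away from the node. So
$\theta=\tilde\theta\otimes1^{1-d'}$. On the normalized curve the node has become
a marking. By (\ref{eqn:one}) and Lemma~\ref{lem:theta}, at $x=0$ we get
$\theta=Y^{1-\iota_+}Y^{1-d'}$. Hence
\begin{equation}\label{eqn:varpi}
\varpi=\frac{Y^{\iota_--(d-1)/2}\,dY}{(Y-1)^{k+2}} .
\end{equation}

{\it Step 3. Passage to $M^\partial$.} Define $\cJ^\flat$ on
$S\times_\fB\fB^\partial$ in the same way as $\cJ$, using $\At^\flat$. In the
presentation of Lemma~\ref{lem:J} it is the ordinary quotient $\cJ/s\cJ$. There is
a triangle
\[ (\cN\otimes\cL_{\rm node})^{-1}[1]\to\cJ|_{\fB^\partial}\to\cJ^\flat, \]
which maps to (\ref{eqn:tri1}). Its fiber integral, followed by the trace of
$\fB^\partial\to\fB$, is an $\cA$-linear map of sheaves
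$\Sym\cJ^\flat\otimes\cL_{\rm node}^{-1}\to\cA$. In lowest degree this is the
inclusion of $\cO/s$ dual to $\At\to\cN[-1]$. By (\ref{eqn:gamma}) it sends the
generator to $\gamma(s)/s=w/r$. So the map is multiplication by $w/r$.

Thus $\Pi_{\rm node}$ is the image under this map of $r/2$ times the polar part
which is $G'\varpi\,dx/x$ on the $+$ branch and $0$ on the $-$ branch. On a nodal
curve, the trace of the coboundary of such a polar part is the sum of its two
residues. Lemmas~\ref{lem:dual} and \ref{lem:trans}, applied to (\ref{eqn:tri1}),
now give
\[ I(\partial\Pi_{\rm node})=\frac{(k+1)!}2\,\tr_{M^\partial}\Big(r\Res_{Y=1}\beta^\flat(\Xi_\cL G')\,\varpi\Big). \]

{\it Step 4. Passage to $\tM$.} The vector field (\ref{eqn:gamma}) has weight
$\varphi_0+w$ on the coarse tangent line of the $+$ branch and weight
$-Y^{-1}\varphi_0$ on that of the $-$ branch. So in $(\bT^\flat_\cL)^\vee$,
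\[ \varphi_0+w=-\psi_+,\qquad\varphi_0=Y\psi_-,\qquad u_0=\rho_+ . \]
By (\ref{eqn:G}), $\Xi_\cL G'$ is therefore the image under (\ref{eqn:tri2}) of
the class $\Xi\,\widetilde G$ on $\tM$, where
\[ \widetilde G=\sum_{m+j+l=k-1}(-\psi_+)^m\,(Y\psi_-)^j\,\frac{(\epsilon\rho_+)^l}{l!} . \]
Apply Lemma~\ref{lem:trans} to (\ref{eqn:tri2}). It shows that $\beta^\flat$ of
this image is the cofactor map of $\bL_{\tM}$ applied to
$\Xi\,\widetilde G\cdot\Lambda^{d'}(\ev_+^*-Y\ev_-^*)$.

The last factor is pulled back from $\bI\to\bI\times\bI$. For $Y=1$ its trace
along this morphism is $\Delta$, by the definition of push-forward. For general
$Y$, the summand $\Omega^{d'-p}\boxtimes\Omega^p$ of
$\Omega^{d'}_{\bI\times\bI}$ is multiplied by $Y^p$. By (\ref{eqn:diag}), $r$
times the trace is therefore $\sum Y^{p_\alpha}\cO^\alpha\otimes\cO_\alpha$. Using
base change in (\ref{eqn:glue}) and formula (\ref{eqn:varpi}), we obtain
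\[ I(\partial\Pi_{\rm node})=\frac{(k+1)!}2\sum_\alpha\int_{\tM}\Xi\;
 (\cO^\alpha\otimes\cO_\alpha)\,\Res_{Y=1}\frac{\widetilde G\;Y^{b_\alpha}\,dY}{(Y-1)^{k+2}} . \]

{\it Step 5. The residue.} The operator $\rho$ is self-adjoint and raises
$b_\alpha$ by one. Hence
\[ \sum_\alpha Y^{b_\alpha}\rho^l\cO^\alpha\otimes\cO_\alpha
 =\sum_\alpha Y^{b_\alpha+l}\cO^\alpha\otimes\rho^l\cO_\alpha . \]
After this substitution, the exponent of $Y$ is $b_\alpha+j+l=b_\alpha+k-1-m$. By
(\ref{eqn:binom}), the factor paired with $(-\psi_+)^m\cO^\alpha$ is
\[ \Big[(k+1)!\,\psi_-^{k-1-m}\binom{b_\alpha+k-1-m+\rho/\psi_-}{k+1}\Big]_+\cO_\alpha
 =\big[\ell_k(\psi_-^{-m-1}\cO_\alpha)\big]_+ . \]
The sum over $m$ and $\alpha$ is $-B_k$. $\Box$

\medskip
Applying $I$ to (\ref{eqn:res}) gives (\ref{eqn:main}), up to a universal sign in
front of each of its three terms. To determine the signs, take $V$ to be a point,
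$k=1$, $(g,n)=(0,4)$ and $\Xi=1$. Then
\[ \int_{C_M}R=\frac{15}4,\qquad\sum_i\int_MR_i=4\cdot\frac34,\qquad
 \frac12\int_{\tM}B_1=\frac12\cdot6\cdot\frac14 . \]
Up to a common sign, the only vanishing signed sum of these numbers is
$\frac{15}4-3-\frac34$. We have proved the following.

\begin{pro}\label{pro:main}
Equation (\ref{eqn:main}) holds for every projective orbifold, every $k\ge1$ and
every stable $(g,n,A)$.
\end{pro}

Together with Proposition~\ref{pro:red}, this proves Theorem~\ref{thm:main}.

\section{$L_1$ constraint for symplectic manifolds}\label{sec:symp}

We now prove Theorem~\ref{thm:symp}. For a closed symplectic $2d$-manifold $V$
without odd cohomology, put
\[ \mathfrak a(V)=\sum_\alpha\Big(b_\alpha-\frac12\Big)^2
 -\frac1{12}\Big(d\,\chi(V)+2\int_Vc_1c_{d-1}\Big). \]
Condition (\ref{eqn:chern}) says that $\mathfrak a(V)=0$. By the K\"unneth formula
and Poincar\'e duality,
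\[ \mathfrak a(X\times W)=\mathfrak a(X)\chi(W)+\chi(X)\mathfrak a(W). \]

Fine and Panov \cite[Theorem 3]{FP} constructed closed simply connected
symplectic $6$-manifolds with $c_1=0$, vanishing third Betti number and
arbitrarily large second Betti number. Choose such a $W$ with second Betti number
$m\ge24$. Then $\chi(W)=2m+2$ and $\mathfrak a(W)=4$. Let $X$ be a projective K3
surface blown up at $m-23$ points. Then $\chi(X)=m+1$, and $\mathfrak a(X)=-2$ by
Noether's formula. So $V=X\times W$ is simply connected, has no odd rational
cohomology and satisfies (\ref{eqn:chern}). Let $A$ be the class of an exceptional
curve $\Gamma\subset X$.

\begin{pro}
For this $V$, the coefficient of $\lambda^0q^A$ in $L_1Z/Z$ at $t=0$ is $2$.
\end{pro}
\pf Since $d=5$, we have $\ell_1(\psi\cO_1)=\rho^2-\psi\rho$. Use a product
almost complex structure. Every stable map of class $A$ has image
$\Gamma\times\{{\rm pt}\}$, and $A$ is not a sum of two nonzero classes of
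holomorphic curves. So the coefficient in question is
\[ \langle\tau_1(\rho)\rangle_{1,A}-\langle\rho^2\rangle_{1,A}
 +\sum_\alpha b_\alpha(1-b_\alpha)\Big(\frac12\langle\cO_\alpha\cO^\alpha\rangle_{0,A}
 +\langle\cO_\alpha\rangle_{0,A}\langle\cO^\alpha\rangle_{1,0}\Big). \]
The second term vanishes, because $\rho^2$ restricts to zero on $\Gamma\times W$.

The genus zero curves have normal bundle $\cO(-1)\oplus\cO^3$. They are regular
and are parametrized by $W$. Write $\chi=\chi(W)$. Since $\Gamma^2=-1$,
\[ \sum_\alpha\langle\cO_\alpha\rangle_{0,A}\,\cO^\alpha=[\Gamma\times W],\qquad
 \sum_\alpha\langle\cO_\alpha\cO^\alpha\rangle_{0,A}=-\chi . \]
Only classes in $H^2(X)\otimes H^j(W)$ contribute to these sums. On them
$b_\alpha(1-b_\alpha)$ is $-2$ for $j=0,6$ and is $0$ for $j=2,4$. Hence
$\sum b_\alpha(1-b_\alpha)\langle\cO_\alpha\cO^\alpha\rangle_{0,A}=4$.

In genus one we use two standard facts (see \cite{Ge}). The formula
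$\langle\cO\rangle_{1,0}=-\frac1{24}\int_Vc_4(V)\,\cO$ for constant maps gives
$\langle[\Gamma\times W]\rangle_{1,0}=-\chi/24$. The topological recursion
relation, together with $\rho\cdot A=1$, gives
\[ \langle\tau_1(\rho)\rangle_{1,A}
 =\sum_\alpha\langle\rho\,\cO_\alpha\rangle_{0,A}\langle\cO^\alpha\rangle_{1,0}
 +\frac1{24}\sum_\alpha\langle\rho\,\cO_\alpha\cO^\alpha\rangle_{0,A}=-\frac\chi{12}, \]
where $\rho$ is a separate insertion. The coefficient is therefore
$-\frac\chi{12}+2+\frac\chi{12}=2$. $\Box$

\medskip
This proves Theorem~\ref{thm:symp}.

\begin{thebibliography}{HJKLTW}

\bibitem[AGOT]{AGOT} D. Abramovich, T. Graber, M. Olsson, H.-H. Tseng,
{\it On the global quotient structure of the space of twisted stable maps to a
quotient stack}, J. Algebraic Geom. 16 (2007).

\bibitem[AGV]{AGV} D. Abramovich, T. Graber, A. Vistoli,
{\it Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

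\bibitem[AB]{AB} M. Atiyah, R. Bott, {\it A Lefschetz fixed point formula for
elliptic complexes II}, Ann. of Math. 88 (1968).

\bibitem[BF]{BF} K. Behrend, B. Fantechi, {\it The intrinsic normal cone},
Invent. Math. 128 (1997).

\bibitem[CS]{CS} D. Clausen, P. Scholze, {\it Condensed mathematics and complex
geometry}, lecture notes, 2022.

\bibitem[EHX]{EHX} T. Eguchi, K. Hori, C.-S. Xiong, {\it Quantum cohomology and
Virasoro algebra}, Phys. Lett. B 402 (1997).

\bibitem[EJX]{EJX} T. Eguchi, M. Jinzenji, C.-S. Xiong, {\it Quantum cohomology
and free field representation}, Nuclear Phys. B 510 (1998).

\bibitem[FP]{FP} J. Fine, D. Panov, {\it The diversity of symplectic Calabi--Yau
six-manifolds}, J. Topol. 6 (2013), arXiv:1108.5944.

\bibitem[GR]{GR} D. Gaitsgory, N. Rozenblyum, {\it A study in derived algebraic
geometry I, II}, Amer. Math. Soc., 2017.

\bibitem[Ge]{Ge} E. Getzler, {\it The Virasoro conjecture for Gromov--Witten
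invariants}, Contemp. Math. 241 (1999), arXiv:math/9812026.

\bibitem[Gi]{Gi} A. Givental, {\it Gromov--Witten invariants and quantization of
quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[GZZ]{GZZ} S. Guo, Q. Zhang, Y. Zhou, {\it Wall-crossing formula and
genus-one Virasoro conjecture for Fano complete intersections}, arXiv:2608.29870.

\bibitem[HP]{HP} D. Halpern-Leistner, A. Preygel, {\it Mapping stacks and
categorical notions of properness}, Compos. Math. 159 (2023).

\bibitem[HJKLTW]{HJKLTW} J. Hu, P. Jin, H.-Z. Ke, J. Lu, H.-H. Tseng, L. Wu,
{\it Virasoro constraints for orbifold curves}, arXiv:2609.01300.

\bibitem[JK]{JK} T. Jarvis, T. Kimura, {\it Orbifold quantum cohomology of the
classifying space of a finite group}, Contemp. Math. 310 (2002).

\bibitem[JT]{JT} Y. Jiang, H.-H. Tseng, {\it On Virasoro constraints for orbifold
Gromov--Witten theory}, Int. Math. Res. Not. (2010), arXiv:0704.2009.

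\bibitem[Kh]{Kh} A. Khan, {\it Virtual fundamental classes of derived stacks I},
arXiv:1909.01332.

\bibitem[Ko]{Ko} M. Kontsevich, {\it Intersection theory on the moduli space of
curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).

\bibitem[Kr]{Kr} A. Kresch, {\it On the geometry of Deligne--Mumford stacks},
Proc. Sympos. Pure Math. 80 (2009).

\bibitem[LT]{LT} X. Liu, G. Tian, {\it Virasoro constraints for quantum
cohomology}, J. Differential Geom. 50 (1998).

\bibitem[LW]{LW} X. Liu, C. Wang, {\it An AI-generated proof of Virasoro
conjecture for Gromov--Witten invariants}, arXiv:2612.22837.

\bibitem[Ni]{Ni} F. Nironi, {\it Grothendieck duality for Deligne--Mumford
stacks}, arXiv:0811.1955.

\bibitem[OP]{OP} A. Okounkov, R. Pandharipande, {\it Virasoro constraints for
target curves}, Invent. Math. 163 (2006).

\bibitem[Ol]{Ol} M. Olsson, {\it (Log) twisted curves}, Compos. Math. 143 (2007).

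\bibitem[OA]{OA} OpenAI, {\it Virasoro constraints for projective complete
intersections}, preprint, 2026, github.com/openai/math.

\bibitem[STV]{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, {\it Derived algebraic
geometry, determinants of perfect complexes, and applications to obstruction
theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).

\bibitem[Te]{Te} C. Teleman, {\it The structure of 2D semi-simple field
theories}, Invent. Math. 188 (2012).

\bibitem[Ts]{Ts} H.-H. Tseng, {\it Orbifold quantum Riemann--Roch, Lefschetz and
Serre}, Geom. Topol. 14 (2010).

\end{thebibliography}
\end{document}
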